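\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ep}{\varepsilon}
\newcommand{\sS}{\mathsf S}
\newcommand{\sT}{\mathsf T}
\newcommand{\cC}{\mathscr C}
\newcommand{\cU}{\mathscr U}
\newcommand{\cD}{\mathscr D}
\newcommand{\law}{\overset{\mathrm{law}}{=}}
\newcommand{\lst}{\le_{\mathrm{st}}}

\title{\textbf{Passage times and directed polymers on diamond lattices:\\ universality for arbitrary weights}}
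\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the recursions of Derrida and Griffiths for passage percolation and directed polymers on diamond hierarchical lattices. We prove that on each of these lattices the fluctuations have a single exponent and a single non-Gaussian limit law. The weights may be discrete, singular or continuous. At zero temperature we only assume that an atom at the top of their support does not percolate, and that their positive part has a moment of order larger than a threshold $\alpha_c$. The first assumption is necessary and $\alpha_c$ cannot be lowered. For first passage percolation this determines the domain of attraction completely. At any positive temperature, under the same moment assumption, either weak disorder holds or the free energy has the zero temperature limit law. The proof compares an arbitrary law with log-concave barriers, by means of a Sperner-type inequality and an isoperimetric inequality.
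\end{abstract}

\section{Introduction}

For a real random variable (r.v.) $X$ we write $F_X$ for its distribution function, $\bar F_X=1-F_X$, and $Q_X(u)=\inf\{x:F_X(x)\ge u\}$ for its quantile function. We set $x_+=\max(x,0)$, and $\lst$ is the stochastic order.

Fix integers $b,s\ge2$, a real r.v.\ $\xi$ and $\beta\in(0,\infty]$. Let $X_0=\xi$ and
\begin{equation}\label{rec}
X_{n+1}\law\Phi_\beta\big(X_n^{ij};\,i\le b,\ j\le s\big),
\end{equation}
where the $X_n^{ij}$ are independent copies of $X_n$, and
\[
\Phi_\infty(x)=\max_{i\le b}\sum_{j\le s}x_{ij},\qquad
\Phi_\beta(x)=\frac1\beta\log\sum_{i\le b}\exp\Big(\beta\sum_{j\le s}x_{ij}\Big).
\]
With the convention $1/\infty=0$, we have
\begin{equation}\label{soft}
0\le\Phi_\beta-\Phi_\infty\le\beta^{-1}\log b .
\end{equation}
We want to find the limit law of $X_n$ and the set of laws of $\xi$ that lead to it. This introduction goes through the following points.

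\smallskip
\noindent$-$ We describe the models behind \eqref{rec} and their relation to the random homogeneous systems of Chen, Duquesne and Shi \cite{CDS}.

\noindent$-$ We review earlier work and the prediction of Derrida and Griffiths \cite{DG}.

\noindent$-$ We state our main result, Theorem \ref{t:main}, which proves this prediction, and Theorem \ref{t:sharp}, which shows that its assumptions are sharp.

\bigskip
\noindent{\large\textbf{The models}}. The diamond lattice $D_0$ is a single edge between two poles. To get $D_{n+1}$, replace each edge of $D_n$ by $b$ parallel branches, each made of $s$ edges in series. Thus $D_n$ has $(bs)^n$ edges, and each of its at most $b^{s^n}$ directed paths between the poles has $s^n$ edges. Give the edges independent weights distributed as $\xi$, and let $H(\pi)$ be the total weight of a path $\pi$.

\begin{example}
\emph{(Passage percolation.)} If $\beta=\infty$, then $X_n$ has the law of the last passage time $\max_\pi H(\pi)$. If $\xi=-\mathbf t$ with $\mathbf t\ge0$, then $-X_n$ is the distance between the poles when the edge lengths are distributed as $\mathbf t$.
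\end{example}

\begin{example}
\emph{(Directed polymers.)} If $\beta<\infty$, then $e^{\beta X_n}$ has the law of the partition function $\mathcal Z_n=\sum_\pi e^{\beta H(\pi)}$. We say that \emph{weak disorder} holds if $\E e^{\beta\xi}<\infty$ and $\mathcal Z_n/\E\mathcal Z_n$ is bounded in $L^\theta$ for some $\theta>1$.
\end{example}

The percolation threshold $p_c\in(0,1)$ of the lattice is the smallest positive fixed point of $p\mapsto1-(1-p^s)^b$.

\bigskip
\noindent{\large\textbf{Previous work}}. The function $\Phi_\infty$ is nondecreasing and $1$-homogeneous, so it defines a homogeneous system in $bs$ variables. Systems in two variables contain the random series-parallel graph of Hambly and Jordan \cite{HJ}. Their critical limit laws were found by Auffinger and Cable \cite{AC}, Morfe \cite{Mo} and Chen, Duquesne and Shi \cite{CDS}; see Ding, He, Liang and Zheng \cite{DHLZ} for speeds away from criticality. In these works $\log X_n$ is studied on scales much larger than one. A bounded change of $\log X_0$ is then negligible, and the stochastic order suffices to remove the influence of the initial law. In \eqref{rec}, a bounded change of $X_0$ may move $X_n$ by $s^n$, which is much more than its fluctuations.

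Laws of large numbers for hierarchical averages are proved by Li and Rogers \cite{LR}. When the averaging function is smooth the fluctuations are Gaussian (Wehr and Woo \cite{WW}, Goldstein \cite{Go}). This does not apply to $\Phi_\infty$, which is not differentiable on the diagonal. For polymers with site disorder, Lacoin and Moreno \cite{LM} bound the variance of the free energy from below, by a multiple of $(s/b)^n$ if $b<s$ and of $n$ if $b=s$. Alberts, Clark and Koci\'c \cite{ACK} and Clark \cite{Cl} obtain limit laws when $\beta$ tends to $0$ with $n$.

For fixed $\beta$, the following picture comes from numerical and perturbative studies, carried out mostly for $s=2$.

\begin{conjecture}[Derrida and Griffiths \cite{DG}, Cook and Derrida \cite{CD}; see also \cite{MG}]\label{conj}
For weights with light tails, the fluctuations of the ground state energy are of order $(s^n)^\chi$ and have a non-Gaussian limit law. The exponent $\chi$ and this law depend only on the lattice. They also describe the free energy in the whole low temperature phase.
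\end{conjecture}

This is the hierarchical form of the strong KPZ universality conjecture. On $\mathbb Z^2$, the analogous limit law was identified for exactly solvable weights by Johansson \cite{Jo}, and the threshold for universality is predicted to be the fifth moment \cite{BBP}. We know of no published proof of Conjecture \ref{conj}.

\bigskip
\noindent{\large\textbf{Statement of the main result}}. Let $\sS X$ denote a sum of $s$ independent copies of $X$, and let $\sT X$ denote a maximum of $b$ independent copies of $\sS X$.

\begin{proposition}\label{p:fixed}
There are $\lambda\in(1,\sqrt s)$ and a non-Gaussian r.v.\ $Y$, with a positive log-concave density on $\R$, such that $\sT Y\law\lambda Y$. Among log-concave solutions of this equation, $\lambda$ is unique and $Y$ is unique up to a dilation.
\end{proposition}

We set
\[
\chi=\frac{\log\lambda}{\log s}\in\big(0,\tfrac12\big)\qquad\text{and}\qquad\alpha_c=\frac{\log(bs)}{\log\lambda}.
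\]
Our two assumptions on the weights are
\begin{gather}
\E[\xi_+^\alpha]<\infty\quad\text{for some }\alpha>\alpha_c,\label{mom}\\
\PP(\xi=\operatorname{ess\,sup}\xi)<p_c .\label{atom}
\end{gather}
The conclusion is that there are $\mu\in\R$ and $c\in(0,\infty)$ such that
\begin{equation}\label{limit}
\frac{X_n-\mu s^n}{c\,\lambda^n}\ \underset{n\to\infty}{\overset{\mathrm{law}}{\longrightarrow}}\ Y .
\end{equation}

\begin{theorem}\label{t:main}
Let $b,s\ge2$ and assume \eqref{mom}.
\begin{itemize}
\item[$(i)$] If $\beta=\infty$ and \eqref{atom} holds, then \eqref{limit} holds.
\item[$(ii)$] If $\beta<\infty$, then exactly one of weak disorder and \eqref{limit} holds.
\item[$(iii)$] If $b\le s$ and $\xi$ is not constant, then \eqref{limit} holds for every $\beta\in(0,\infty)$. For any $b$ and $s$, under \eqref{atom}, it holds for all large $\beta$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{t:sharp}
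Let $\beta=\infty$. Suppose that \eqref{atom} fails, or that $\E[\xi_+^\alpha]=\infty$ for some $\alpha\in(0,\alpha_c)$. Then no affine normalization of $X_n$ converges in law to $Y$.
\end{theorem}

\begin{example}
\emph{(First passage percolation.)} If $\xi=-\mathbf t$ with $\mathbf t\ge0$, then \eqref{mom} is automatic. So the distance between the poles, suitably normalized, converges in law to $-Y$ \emph{if and only if} $\PP(\mathbf t=\operatorname{ess\,inf}\mathbf t)<p_c$. No moment of $\mathbf t$ is needed.
\end{example}

\begin{example}
\emph{(The lattice $b=s=2$.)} Here $p_c=(\sqrt5-1)/2$. Bernoulli$(p)$ weights satisfy \eqref{limit} at zero temperature if $0<p<p_c$, and at every positive temperature if $0<p<1$. The numerical value $\chi\approx0.30$ of \cite{DG} would give $\alpha_c=2/\chi\approx6.7$.
\end{example}

\begin{remark}
We have no formula for $\lambda$. We also leave open the borderline case where $\xi_+$ has all moments of order less than $\alpha_c$ and none of order larger than $\alpha_c$.
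\end{remark}

\medskip
\noindent{\large\textbf{The method}}. As in \cite{AC,CDS}, we place the law of $X_n$ between two barriers by induction on $n$. Our barriers bound differences of quantiles, as in the dispersive order. Convolution with a fixed law preserves that order only when this law is log-concave (Lewis and Thompson \cite{LT}), which seems to restrict the approach to log-concave weights. The main point of this paper is that only the \emph{barrier} has to be log-concave. Moreover, the comparison can be made at a fixed resolution $L$, which ignores atoms and gaps, and summation does not degrade this resolution.

One direction is a chain argument in the spirit of Sperner theory for log-concave products (Harper \cite{Ha}). The other is an isoperimetric inequality akin to those of Bollob\'as and Leader \cite{BL}, which we prove by pooling adjacent violators \cite{Ay}. Large weights are removed by a truncation whose error obeys a recursion of Derrida--Retaux type \cite{DR}.

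\bigskip
\noindent{\large\textbf{Organization of the paper}}. Section \ref{s:prelim} constructs $Y$, proves the two comparison inequalities and builds the barriers. Section \ref{s:recipe} combines them into a general statement, Theorem \ref{t:recipe}. In Section \ref{s:proof} we deduce Theorem \ref{t:main} and Proposition \ref{p:fixed} from it and from four propositions, whose proofs fill Sections \ref{s:tight} to \ref{s:weak}. Theorem \ref{t:sharp} is proved in Section \ref{s:sharp}.

\section{Preliminary estimates}\label{s:prelim}

Unless otherwise stated, $C$, $c_0$ and the constants in $O(\cdot)$ depend only on $b$, $s$ and the fixed point $Y$ chosen below. We write $\hat u=\min(u,1-u)$, and $\|\cdot\|$ is the supremum norm.

\subsection{Basic properties of profiles}

Let $\cC$ be the set of continuous concave functions on $[0,1]$ that are positive on $(0,1)$. If $V$ has a log-concave density $f$, its \emph{profile} is $\rho=f\circ Q_V$. This gives a bijection between log-concave densities modulo translations and $\cC$ (Bobkov \cite[Proposition A.1]{Bo}), and $Q_V(v)-Q_V(u)=\int_u^v1/\rho$. The profile of $aV$ is $\rho/a$. We call $\rho$ \emph{full} if $f>0$ on $\R$; then $\rho(0)=\rho(1)=0$. By concavity, for $\rho\in\cC$, $u\in(0,1)$ and $v\in[0,1]$,
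\begin{equation}\label{conc}
\rho(u)\ge\|\rho\|\,\hat u\qquad\text{and}\qquad|\rho(v)-\rho(u)|\le\rho(u)\,|v-u|/\hat u .
\end{equation}

Log-concavity is preserved by independent sums and by maxima of i.i.d.\ r.v.s. We write $\rho\star\sigma$ for the profile of a sum, so that $\sS V$ has profile $\rho^{\star s}$. The profile of $\sT V$ is
\[
T\rho=M(\rho^{\star s}),\qquad\text{where}\quad M\sigma(u^b)=bu^{b-1}\sigma(u).
\]
Note that $T(a\rho)=aT\rho$. The maximum of a log-concave density is comparable to the inverse of its standard deviation, so $\|\rho^{\star s}\|\ge c_0\|\rho\|$.

We use the following result of Efron \cite{Ef}. Let $V_1,\dots,V_s$ be independent, either all with log-concave densities or all with log-concave mass functions on $\mathbb Z$. Then the law of $(V_1,\dots,V_s)$ given $\sum_jV_j=t$ is stochastically nondecreasing in $t$ for the coordinatewise order. By Kamae and Krengel \cite{KK}, these laws are the marginals of a coordinatewise nondecreasing process $\Gamma(t)$, which we call a \emph{chain}. We have $\sum_j\Gamma_j(t)=t$. So in the discrete case each step raises one coordinate by one, and in the continuous case $\Gamma$ is Lipschitz.

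For an arbitrary r.v.\ $Z$ and $\rho\in\cC$, we write $Z\succeq\rho$ if $Q_Z(v)-Q_Z(u)\ge\int_u^v1/\rho$ for all $0<u<v<1$. Equivalently, $Z$ has a density $f_Z$ with $f_Z\le\rho\circ F_Z$ a.e.

\begin{lemma}\label{l:chain}
Let $\rho$ be full and $Z\succeq\rho$. Let $\gamma\ge0$, and let $J\subset(0,1)$ be an open interval such that $Q_Z(v)-Q_Z(u)\ge(1+\gamma)\int_u^v1/\rho$ for $u<v$ in $J$. Write $\sS Z=Z_1+\dots+Z_s$. Then for a.e.\ $x$,
\[
f_{\sS Z}(x)\Big(1+\gamma\,\PP\big(F_Z(Z_j)\in J\text{ for all }j\ \big|\ \sS Z=x\big)\Big)\le\rho^{\star s}\big(F_{\sS Z}(x)\big).
\]
In particular $\sS Z\succeq\rho^{\star s}$ and $\sT Z\succeq T\rho$.
\end{lemma}

\begin{proof}
Let $V$ have profile $\rho$, and set $\phi=Q_Z\circ F_V$. Let $\Gamma$ be a chain for $s$ copies of $V$, independent of $S=\sS V$. Set $\Sigma(t)=\sum_j\phi(\Gamma_j(t))$. We may take $Z_j=\phi(\Gamma_j(S))$, so that $\sS Z=\Sigma(S)$.

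Since $\phi$ expands distances, so does $\Sigma$, and its generalized inverse $\Theta$ is $1$-Lipschitz. Where $\Theta'(x)>0$ we have $\Sigma(\Theta(x))=x$. Let $\iota(t)$ be the indicator that $F_V(\Gamma_j(t))\in J$ for all $j$. Then $\Theta'(x)\big(1+\gamma\iota(\Theta(x))\big)\le1$ a.e. For measurable $\Psi\ge0$, the change of variable $t=\Theta(x)$ gives
\[
\E\big[\Psi(\sS Z)(1+\gamma\iota(S))\big]\le\int\Psi(x)\,\E f_S(\Theta(x))\,dx .
\]
Finally $f_S=\rho^{\star s}\circ F_S$ and $\E F_S(\Theta(x))=F_{\sS Z}(x)$, so we conclude by Jensen's inequality.
\end{proof}

\subsection{Construction of the fixed point}

\begin{lemma}\label{l:fixed}
There are $\lambda\in(1,\sqrt s]$ and a r.v.\ $Y$ with a full profile $\rho_*$ such that $\|\rho_*\|=1$ and $\sT Y\law\lambda Y$. The profiles $\rho_*^{\star k}$, $k\ge1$, are strictly concave, and the convex function $I=-\log\bar F_Y$ satisfies
\begin{equation}\label{tail}
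I(sx/\lambda)\sim sI(x)\qquad\text{as }x\to\infty .
\end{equation}
\end{lemma}

\begin{proof}
The set $\{\rho\in\cC:\rho(\frac12)=1\}$ is convex, and compact for locally uniform convergence on $(0,1)$. By \eqref{conc}, convergence of profiles is equivalent to weak convergence of the laws centred at their medians. So $\rho\mapsto T\rho/T\rho(\frac12)$ is continuous. The Schauder--Tychonoff theorem gives a log-concave $Y$ and $\lambda>0$ such that $\sT Y$ is a translate of $\lambda Y$ in law. We dilate $Y$ so that $\|\rho_*\|=1$.

Take $\xi=Y$ and $\beta=\infty$. Resampling an edge can lower $X_n$ only if this edge is on the optimal path. As $Y$ has exponential moments, the Efron--Stein inequality gives
\[
\lambda^{2n}\Var Y=\Var X_n\le s^n\,\E\max_e(\xi_e-\xi_e')^2\le Cn^2s^n ,
\]
where $\xi'_e$ is the resampled weight. Hence $\lambda\le\sqrt s$. Since $\lambda\ne s$, we can translate $Y$ so that $\sT Y\law\lambda Y$.

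Each endpoint $y$ of the support satisfies $\lambda y=sy$, so it is $0$ or infinite. From $\lambda\E Y\ge s\E Y$ we get $\E Y\le0$, so the left endpoint is $-\infty$. If the right endpoint were $0$, we would have $b\,\E e^{\theta Y}\le e^{-1}$ for a large $\theta$. Jensen's inequality and a sum over paths would give $\theta\lambda^n\E Y\le-s^n$ for all $n$, which is impossible. So $\rho_*$ is full.

The fixed point equation implies
\begin{equation}\label{tail2}
\bar F_Y(x/s)^s\le\bar F_{\sS Y}(x)\le\bar F_Y(x/\lambda)\le b\,\bar F_{\sS Y}(x).
\end{equation}
Thus $I(sx/\lambda)\le sI(x)$. Conversely, $\sum_jY_j>sx$ implies $\sum_jI(Y_j)\ge sI(x)$ by convexity, and the $I(Y_j)$ are standard exponential r.v.s. With \eqref{tail2} this proves \eqref{tail}.

Suppose $\lambda\le1$. Then $I(sx)\le sI(x)$ for $x\ge0$, so $I'$ increases to a finite limit $\theta>0$. Hence $\E e^{\theta Y}=\infty$, and $\bar F_Y(x-y)/\bar F_Y(x)\to e^{\theta y}$ for each $y$. By Fatou's lemma $\bar F_{\sS Y}(x)/\bar F_Y(x)\to\infty$, contradicting \eqref{tail2}. So $\lambda>1$.

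Let $f$ and $g$ be positive log-concave densities on $\R$. Then $(\log f*g)'(t)$ is the mean of $(\log f)'(y)$ under the density proportional to $f(y)g(t-y)$. The function $(\log f)'$ is nonincreasing and nonconstant. For $t<t'$, the ratio $g(t'-y)/g(t-y)$ is nondecreasing and nonconstant in $y$. So this mean strictly decreases in $t$, and $f*g$ is strictly log-concave. This proves strict concavity of $\rho_*^{\star k}$ for $k\ge2$. The case $k=1$ follows because $\lambda Y$ has density $bF_{\sS Y}^{b-1}f_{\sS Y}$.
\end{proof}

From now on $Y$, $\lambda$ and $\rho_*$ are fixed. We have $\lambda T\rho_*=\rho_*$.

\subsection{Two comparison inequalities at a fixed resolution}

\begin{definition}
Let $L>0$, $g\in\cC$ and $q\in[0,1)$. We write
\begin{align*}
X\in\cU(L,g)\quad&\text{if }F_X(x+L)-F_X(x)\le g(F_X(x))\text{ for all }x,\\
X\in\cD(L,g,q)\quad&\text{if }F_X(x+L)-F_X(x)\ge g(F_X(x))\text{ whenever }F_X(x)\ge q .
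\end{align*}
\end{definition}

The first condition says that $X$ is spread out, and the second that it is concentrated. In the rest of this subsection $g$ is $\eta$-Lipschitz with $\eta\le\frac12$. We set $h=\|g\|$ and $\psi(u)=u+g(u)$; the function $\psi$ is increasing.

\begin{lemma}\label{l:elem}
$(i)$ $\cU(L,g)\subset\cU(2L,(2+\eta)g)$ and $\cD(L,g,q)\subset\cD(2L,(2-\eta)g,q)$.

\noindent$(ii)$ Let $X\lst X'\lst X+B$ with $0\le B<L$. If $X\in\cU(L,g)$, then $X'\in\cU(L-B,g)$. If $X\in\cD(L,g,q)$, then $X'\in\cD(L+B,g,q)$.
\end{lemma}

\begin{proof}
For $(i)$, apply the assumption twice and use the Lipschitz bound. For $(ii)$, use the monotonicity of $\psi$ and $F_X(x-B)\le F_{X'}(x)\le F_X(x)$.
\end{proof}

\begin{proposition}\label{p:U}
Assume that $\min g>0$ and $h\le c_0$. If $X\in\cU(L,g)$, then
\[
\sT X\in\cU\big(L,\,(1+2\eta)Tg+Ch^{3/2}\big).
\]
\end{proposition}

\begin{proof}
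Let $V_1,\dots,V_s$ be i.i.d.\ with profile $(1+2\eta)g$, density $f$ and distribution function $G$. Their support is bounded. Let $S$ be their sum and $g_S=(1+2\eta)g^{\star s}$ its profile. Set $\phi=Q_X\circ G$, so that $\sS X=\sum_j\phi(V_j)$.

Let $y$ and $y+1$ be interior points of the support. Since $(1+2\eta)g\ge g(u)$ on $[u,\psi(u)]\cap[0,1]$, we have $G(y+1)\ge\psi(G(y))$. If $x<\phi(y)$, then $F_X(x)<G(y)$, hence $F_X(x+L)<G(y+1)$, that is, $x+L<\phi(y+1)$. Therefore
\begin{equation}\label{step}
\phi(y+1)\ge\phi(y)+L .
\end{equation}

Write $V_j=N_j+U_j$ with $N_j\in\mathbb Z$ and $U_j\in[0,1)$, and set $N=\sum_jN_j$. Let $\PP_U$ be the conditional law given the $U_j$. Under $\PP_U$ the $N_j$ are independent, with log-concave mass functions proportional to $f(\cdot+U_j)$. We claim that, uniformly in $k\in\mathbb Z$,
\begin{equation}\label{riem}
\PP_U(N=k)=f_S(k)+O(h^2),\qquad\PP_U(N<k)=F_S(k)+O(h).
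\end{equation}
Indeed, $f$ is unimodal and bounded by $2h$. So for $|w|\le s$, the sequences $a^w=(f(k+w))_{k\in\mathbb Z}$ have supremum $O(h)$, sum $1+O(h)$ and mutual $\ell^1$ distances $O(h)$. Changing the shifts, or normalizing the factors, thus alters $a^{w_1}*\dots*a^{w_s}$ by $O(h^2)$ in $\ell^\infty$ and by $O(h)$ in $\ell^1$. The average of this convolution over $w_1,\dots,w_{s-1}\in[0,1]$, with $w_s=-\sum_{j<s}w_j$, is $(f_S(k))_k$. Since $\sum_{j<k}f_S(j)=F_S(k)+O(h)$, we get \eqref{riem}.

Fix $U$, and take a chain $\Gamma$ for the $N_j$ that is independent of $N$. Set $\Sigma(k)=\sum_j\phi(\Gamma_j(k)+U_j)$, so that $\Sigma(N)$ has the conditional law of $\sS X$. By \eqref{step}, $\Sigma(k+1)\ge\Sigma(k)+L$. Let $K$ be the first $k$ with $\Sigma(k)>x$; if there is none, let $K$ exceed the largest value of $N$ by one. Only $k=K$ can satisfy $x<\Sigma(k)\le x+L$. By \eqref{riem} and Jensen's inequality,
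\begin{align*}
\PP_U(x<\sS X\le x+L)&\le\PP_U(N=K)\le g_S\big(\E_UF_S(K)\big)+Ch^2,\\
\PP_U(\sS X\le x)&=\PP_U(N<K)=\E_UF_S(K)+O(h).
\end{align*}
The density $f_S$ is $Ch^2$-Lipschitz and $(g_S^2)'\circ F_S=2f_S'$. Hence $|g_S(u)-g_S(v)|\le Ch|u-v|^{1/2}$. Averaging over $U$ with Jensen's inequality, we get $\sS X\in\cU(L,g_S+Ch^{3/2})$. To pass to the maximum, use $(u+\Delta)^b-u^b\le bu^{b-1}\Delta+b^2\Delta^2$ with $\Delta=O(h)$.
\end{proof}

The opposite comparison rests on the following isoperimetric inequality.

\begin{lemma}\label{l:iso}
Let $(a_k)_{k\in\mathbb Z}$ be a positive log-concave mass function, and let $G$ be the distribution function of a positive log-concave density on $\R$. Set $\tau(u)=G(G^{-1}(u)+1)$ for $u\in[0,1]$, and $H(m)=\sum_ka_kG(m-k)$. If $(p_k)$ is a nonincreasing sequence in $[0,1]$ and $\sum_ka_kp_k=H(m)$ with $m\in\R$, then
\[
\sum_ka_k\max\big(\tau(p_k),p_{k-1}\big)\ge H(m+1).
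\]
\end{lemma}

\begin{proof}
By truncation and dominated convergence, it suffices to treat indices $0\le k\le n$ and $p_k\in(0,1)$, with the term $k=0$ replaced by $a_0\tau(p_0)$. Write $p_k=G(m_k-k)$. The left-hand side becomes
\begin{equation}\label{cost}
\sum_{k\ge0}a_k\tau(p_k)+\sum_{k\ge1}a_k\big(G(m_{k-1}+1-k)-G(m_k+1-k)\big)_+ .
\end{equation}
It equals $H(m+1)$ when all the $m_k$ equal $m$. We reach this sequence in two steps, each of which preserves $\sum_ka_kp_k$ and does not increase \eqref{cost}.

\emph{Step 1: making $(m_k)$ nonincreasing.} For an interval $J$ of indices, define $m(J)$ by
\[
\sum_{k\in J}a_kG(m(J)-k)=\sum_{k\in J}a_kp_k .
\]
If $J$ is split into two intervals, $m(J)$ lies between their two values, strictly so if these differ. Let $J_1$ be the longest initial interval that maximizes $m(J)$. Remove it and repeat, to get blocks $J_1,J_2,\dots$ Set $\tilde m_k=m(J_i)$ for $k\in J_i$, and $\tilde p_k=G(\tilde m_k-k)$. Then $(\tilde m_k)$ is nonincreasing.

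Every initial part $J'$ of a block $J_i$ has $m(J')\le m(J_i)$. So the partial sums of $a_k(\tilde p_k-p_k)$ are nonnegative, and they vanish at the end of each block. By log-concavity $\tau$ is concave, so $\tau'(p_k)$ is nondecreasing in $k$. Summation by parts gives
\[
\sum_ka_k\big(\tau(\tilde p_k)-\tau(p_k)\big)\le\sum_k\tau'(p_k)\,a_k(\tilde p_k-p_k)\le0 .
\]
For $(\tilde m_k)$, a term of the second sum in \eqref{cost} vanishes unless $k$ starts a block. For such $k$, the same partial sums show that $m_{k-1}\ge\tilde m_{k-1}\ge\tilde m_k\ge m_k$. So the second sum does not increase either.

\emph{Step 2: making it constant.} For a nonincreasing sequence $(\tilde m_k)$, \eqref{cost} equals
\[
a_0\tau(\tilde p_0)+\sum_{k=0}^na_{k+1}\tilde p_k,\qquad\text{with }a_{n+1}:=0 .
\]
The numbers $d_k=a_k(\tilde p_k-G(m-k))$ add up to $0$, and they are first nonnegative and then nonpositive. The ratios $a_{k+1}/a_k$ are nonincreasing. Hence $\sum_k(a_{k+1}/a_k)d_k\ge0$ and $\tilde p_0\ge G(m)$. So the constant sequence $m$ gives a value that is no larger.
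\end{proof}

\begin{proposition}\label{p:D}
Assume that $g(0)=g(1)=0$, $q>0$ and $\eta+q^{1/3}/h\le c_0$. If $X\in\cD(L,g,q)$, then
\[
\sT X\in\cD\big(L,\,(1-C\eta-Cq^{1/3}/h)\,Tg,\,q^{4/3}\big).
\]
\end{proposition}

\begin{proof}
\emph{Two summands.} Let $g_1,g_2\in\cC$ be $\eta$-Lipschitz and vanish at $0$ and $1$. Let $Z_i\in\cD(L,g_i,0)$, $i=1,2$, be independent. We prove that
\begin{equation}\label{two}
Z_1+Z_2\in\cD\big(L,(1-C\eta)\,g_1\star g_2,0\big).
\end{equation}
Let $V_1,V_2$ be independent, with profiles $g_i/(1+\eta)$, densities $f_i$ and distribution functions $G_i$. The functions $\log f_i$ are $\eta$-Lipschitz on $\R$, and $G_i(y+1)\le G_i(y)+g_i(G_i(y))$. Let $\phi=Q_{Z_1}\circ G_1$, and let $\tau$ be associated with $G_2$ as in Lemma \ref{l:iso}. Then
\[
\phi(y+1)\le\phi(y)+L\qquad\text{and}\qquad F_{Z_2}(z+L)\ge\tau(F_{Z_2}(z)).
\]

Fix $x$ such that $v=F_{Z_1+Z_2}(x)\in(0,1)$; otherwise there is nothing to prove. Take $Z_1=\phi(V_1)$ with $V_1$ independent of $Z_2$, and condition on the fractional part $U$ of $V_1$. Set
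\[
a_k=\PP_U(V_1=k+U),\qquad p(y)=F_{Z_2}(x-\phi(y)),\qquad p_k=p(k+U).
\]
We have $a_k=(1+O(\eta))f_1(y)$ whenever $|y-k-U|\le1$. Since $p$ is monotone, $v_U=\sum_ka_kp_k$ satisfies $v_U=(1+O(\eta))v$ and $1-v_U=(1+O(\eta))(1-v)$. Moreover
\[
F_{Z_2}\big(x+L-\phi(k+U)\big)\ge\max\big(\tau(p_k),p_{k-1}\big).
\]
Define $m$ by $H(m)=v_U$. By Lemma \ref{l:iso},
\[
\PP_U(x<Z_1+Z_2\le x+L)\ge H(m+1)-H(m).
\]
Now $H'=(1+O(\eta))f_1*f_2$ on $\R$, and $\log(f_1*f_2)$ is $\eta$-Lipschitz. So the right-hand side is at least $(1-C\eta)\,(g_1\star g_2)(w)$, where $w=F_{V_1+V_2}(m)$ satisfies $|w-v|\le C\eta\hat v$. By \eqref{conc} we get \eqref{two}.

\emph{The general case.} The profile $g_1\star g_2$ is again $\eta$-Lipschitz and vanishes at $0$ and $1$, so \eqref{two} can be iterated. The r.v.\ $\tilde X=\max(X,Q_X(q))$ belongs to $\cD(L,g,0)$. Hence $\sS\tilde X\in\cD(L,(1-C\eta)g^{\star s},0)$.

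We have $\bar F_X\le\bar F_{\tilde X}\le\bar F_X/(1-q)$. Replacing one summand at a time gives
\[
\bar F_{\sS X}\le\bar F_{\sS\tilde X}\le\bar F_{\sS X}/(1-q)^s .
\]
Let $u=F_{\sS X}(x)$ and $\tilde u=F_{\sS\tilde X}(x)$, and suppose that $u^b\ge q^{4/3}$. Then $u\ge q^{2/3}$, so $0\le u-\tilde u\le Cq(1-u)\le Cq^{1/3}\hat u$. By \eqref{conc} we have $g^{\star s}(u)\ge c_0h\hat u$, and
\[
F_{\sS X}(x+L)-u\ge\tilde u-u+(1-C\eta)g^{\star s}(\tilde u)\ge(1-C\eta-Cq^{1/3}/h)\,g^{\star s}(u).
\]
We conclude with $(u+\Delta)^b-u^b\ge bu^{b-1}\Delta$.
\end{proof}

\subsection{Estimates on a one parameter family of barriers}

The two propositions require Lipschitz profiles, so we have to modify the tails of $Y$. The next lemma shows that a sum hardly feels this modification, even at levels more extreme than those modified.

\begin{lemma}\label{l:out}
Set $\lambda_1=\lambda^{1/3}$. There is $\delta\in(0,\frac13)$ such that the following holds for all small $\ep>0$. Let $Z$ have a full profile $\rho$ with $\rho_*/\lambda_1\le\rho\le\rho_*$ on $[\ep,1-\ep]$. Write $\sS Z=\sum_jZ_j$, and let $\mathcal O$ be the event that $F_Z(Z_j)\notin(\ep,1-\ep)$ for some $j$. If $\ep^{2/3}\le F_{\sS Z}(t)\le1-\ep^{1+\delta}$, then
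\[
\PP(\mathcal O\mid\sS Z>t)+\PP(\mathcal O\mid\sS Z\le t)+\PP(\mathcal O\mid\sS Z=t)\le C\ep^\delta .
\]
\end{lemma}

\begin{proof}
Let $R=Q_Y(1-\ep)$, so that $I(R)=\log(1/\ep)$. After a translation, $Z=\phi(Y)$ with $\phi$ increasing and $y\le\phi(y)\le\lambda_1y$ on $[0,R]$. Set $\lambda_2=\lambda^{2/3}$. We first show that
\begin{equation}\label{right}
\PP(Z_1>\phi(R)\mid\sS Z>t)\le C\ep^\delta .
\end{equation}

Suppose $t\le\lambda_2R$. By convexity and \eqref{tail},
\[
sI(\lambda_2R/s)\le\tfrac{\lambda_2}{\lambda}\,sI(\lambda R/s)+sI(0)=\big(\tfrac{\lambda_2}{\lambda}+o(1)\big)I(R).
\]
So $\PP(\sS Z>t)\ge\bar F_Y(\lambda_2R/s)^s\ge\ep^{1-\delta}$ if $\delta<1-\lambda_2/\lambda$, and \eqref{right} follows.

Suppose $t>\lambda_2R$, and set $a=(\lambda_2-\lambda_1)/s$. Iterating \eqref{tail}, we get $\bar F_Z(aR)\le\bar F_Y(aR/\lambda_1)\le\ep^{2\delta}$ if $\delta$ is small enough. By log-concavity, $\bar F_Z(\phi(R)+aR)\le\ep\bar F_Z(aR)/\bar F_Z(0)$. If $\sS Z>t$, then $Z_1>\phi(R)+aR$ or $Z_j>aR$ for some $j\ge2$. Hence $\PP(Z_1>\phi(R),\,\sS Z>t)\le C\ep^{1+2\delta}$, which gives \eqref{right} again.

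Split $\mathcal O$ into an increasing event $\mathcal O_+$ (some summand is too large) and a decreasing event $\mathcal O_-$ (some summand is too small). By Harris' inequality $\PP(\mathcal O_-\mid\sS Z>t)\le s\ep$. Clearly $\PP(\mathcal O\mid\sS Z\le t)\le2s\ep^{1/3}$. Finally, by Efron's theorem, $\PP(\mathcal O\mid\sS Z=t)\le\PP(\mathcal O_+\mid\sS Z>t)+\PP(\mathcal O_-\mid\sS Z\le t)$.
\end{proof}

For later use, note that for small $\ep$,
\begin{equation}\label{range}
u^b\in[\ep/2,\,1-\ep/2]\quad\Longrightarrow\quad u\in[2\ep^{2/3},\,1-2\ep^{1+\delta}] .
\end{equation}

We define two barriers. The first one is the profile of $Y$ conditioned on $\ep<F_Y(Y)<1-\ep$:
\[
\rho_\ep^+(u)=\frac{\rho_*(\ep+(1-2\ep)u)}{1-2\ep}.
\]
The second one, $\rho_\ep^-$, equals $\rho_*$ on $[\ep,1-\ep]$, vanishes at $0$ and $1$, and is affine on $[0,\ep]$ and on $[1-\ep,1]$. For small $\ep$ both are $1/\ep$-Lipschitz and have norm in $[\frac12,2]$. Both tend uniformly to $\rho_*$ as $\ep\to0$. Let $u_\ep$ be the point of $[\ep,1-\ep]$ closest to $u$. By concavity, for small $\ep$,
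\begin{equation}\label{clamp}
\rho_\ep^+(u)\ge\rho_*(u_\ep)\ge\max(\rho_*(u),\ep).
\end{equation}

\begin{lemma}\label{l:heal}
For small $\ep$ and all $\ep'\in[\ep/2,\ep]$,
\[
\lambda T\rho_\ep^+\le(1+C\ep^\delta)\,\rho_{\ep'}^+\qquad\text{and}\qquad\lambda T\rho_\ep^-\ge(1-C\ep^\delta)\,\rho_{\ep'}^- .
\]
\end{lemma}

\begin{proof}
Let $Y^\pm$ have profile $\rho_\ep^\pm$ and the same median as $Y$. The law of $\sS Y^+$ is that of $\sS Y$ given $\mathcal O^c$. The measures $\PP(\sS Y\in\cdot\,,\mathcal O^c)$ and $\PP(\sS Y^-\in\cdot\,,\mathcal O^c)$ are equal.

Let $u=F_{\sS Y}(t)\in[2\ep^{2/3},1-2\ep^{1+\delta}]$. Lemma \ref{l:out} applies to $Y$ at $t$. It gives $F_{\sS Y^-}(t)\ge u/2$ and $\bar F_{\sS Y^-}(t)\ge(1-u)/2$, so it also applies to $Y^-$ at $t$. Therefore the density, the distribution function and the tail of $\sS Y^\pm$ at $t$ equal those of $\sS Y$, up to factors $1+O(\ep^\delta)$. By \eqref{conc}, $(\rho_\ep^\pm)^{\star s}(u)=(1+O(\ep^\delta))\rho_*^{\star s}(u)$. By \eqref{range},
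\[
\lambda T\rho_\ep^\pm=(1+O(\ep^\delta))\,\rho_*\qquad\text{on }[\ep',1-\ep'] .
\]
Outside this interval we use concavity. The function $T\rho_\ep^-$ lies above its chords. The function $T\rho_\ep^+$ is smaller at $\ep'$ and at $1-\ep'$ than at $\frac12$, so $T\rho_\ep^+(u)\le T\rho_\ep^+(u_{\ep'})$. We conclude by \eqref{clamp}.
\end{proof}

\section{Proof of the main result}

\subsection{A general recipe for lower and upper bounds}\label{s:recipe}

For $0<u<v<1$ we measure the width of a r.v.\ $X$ by
\[
w_{u,v}(X)=\frac{Q_X(v)-Q_X(u)}{Q_Y(v)-Q_Y(u)} .
\]

\begin{theorem}\label{t:recipe}
Fix $\nu\in(1,\lambda)$. There are $\ep_0$ and $C$, which also depend on $\nu$, with the following property. Let $0<\ep\le\ep_0$ and $L>0$, and let $(V_n)_{n\ge0}$ satisfy
\[
\sT V_n\lst V_{n+1}\lst\sT V_n+\ep L\nu^n .
\]
Then for all $0<u<v<1$:
\begin{itemize}
\item[$(i)$] if $V_0\in\cU(L,\ep^4\rho_\ep^+)$, then $\liminf_n\lambda^{-n}w_{u,v}(V_n)\ge(1-C\ep^\delta)L\ep^{-4}>0$;
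\item[$(ii)$] if $V_0\in\cD(L,\ep^4\rho_\ep^-,\ep^{15})$, then $\limsup_n\lambda^{-n}w_{u,v}(V_n)\le(1+C\ep^\delta)L\ep^{-4}$.
\end{itemize}
\end{theorem}

\begin{proof}
Choose $\theta\in[\frac12,1)$ with $\lambda\theta^4>\nu$, and set $\ep_n=\ep\theta^n$. Starting from $L_0=L$ and $\ell_0=\ep^4$, we construct $L_n>0$ and $\ell_n\in[\ep_n^4/3,\ep_n^4]$ such that
\[
V_n\in\cU(L_n,\ell_n\rho_{\ep_n}^+)\ \text{ in case }(i),\qquad V_n\in\cD(L_n,\ell_n\rho_{\ep_n}^-,\ep_n^{15})\ \text{ in case }(ii).
\]
We also require that $A_n=L_n/(\lambda^n\ell_n)$ is at least $A_0/2$. This implies $L_n\ge L(\lambda\theta^4)^n/6$.

Suppose this is done at rank $n$. We apply Proposition \ref{p:U} or Proposition \ref{p:D}, with $\eta=\ep_n^3$ and $h\in[\ell_n/2,2\ell_n]$. In case $(i)$, $h^{3/2}\le C\ep_n\ell_n\rho^+_{\ep_{n+1}}$ by \eqref{clamp}. In case $(ii)$, $q^{1/3}/h\le6\ep_n$ and $q^{4/3}\le\ep_{n+1}^{15}$. By Lemma \ref{l:heal} and Lemma \ref{l:elem} $(ii)$, $V_{n+1}$ belongs to the required class, with $L_{n+1}$ and $\ell_{n+1}$ replaced by
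\[
L'=L_n\mp\ep L\nu^n\qquad\text{and}\qquad\ell'=(1\pm C\ep_n^\delta)\,\ell_n/\lambda .
\]
The upper signs refer to case $(i)$. For small $\ep$ we have $\ell'\le\ep_{n+1}^4$. A bounded number of applications of Lemma \ref{l:elem} $(i)$ brings $\ell'$ into $[\ep_{n+1}^4/3,\ep_{n+1}^4]$, and changes $L'/\ell'$ by a factor $1+O(\ep_n^3)$. This defines $L_{n+1}$ and $\ell_{n+1}$, and
\[
A_{n+1}/A_n=1+O\Big(\ep_n^\delta+\ep\big(\nu/(\lambda\theta^4)\big)^n\Big).
\]
These errors are summable. So the induction goes on, and $A_n=(1+O(\ep^\delta))L\ep^{-4}$ for all $n$.

Consider the iteration of $z\mapsto z+\ell_n\rho_{\ep_n}^\pm(z)$. Since $\ell_n\to0$ and $\rho^\pm_{\ep_n}\to\rho_*$, it needs $(1+o(1))\ell_n^{-1}\int_u^v1/\rho_*$ steps to go from $u+o(1)$ to $v$. In case $(i)$, the atoms of $V_n$ have mass at most $2\ell_n$, and the iterates bound $F_{V_n}(Q_{V_n}(u)+kL_n)$, $k\ge0$, from above. In case $(ii)$ they bound it from below. Both claims follow, because $L_n/\ell_n=\lambda^nA_n$.
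\end{proof}

\subsection{Proof of Theorem \ref{t:main}}\label{s:proof}

Let $(X_n)$ be as in \eqref{rec}, let $a_n=Q_{X_n}(\frac12)$, and set
\[
c=\inf_{0<u<v<1}\ \liminf_{n\to\infty}\ \lambda^{-n}w_{u,v}(X_n)\ \in[0,\infty].
\]
We use four propositions, which are proved in the next four subsections.

\begin{proposition}\label{p:tight}
Under \eqref{mom}, the sequence $\lambda^{-n}(X_n-a_n)$ is tight.
\end{proposition}

\begin{proposition}\label{p:spread}
Let $1-p_c<u<v<1$. There is $K=K(u,v)<\infty$ such that, if $Q_{X_n}(v)-Q_{X_n}(u)>K/\beta$ for some $n\ge0$, then $c>0$.
\end{proposition}

\begin{proposition}\label{p:rigid}
Let $Z\succeq\rho_*$, and suppose that the law of $Z$ is not a translate of that of $Y$. Then there is $\gamma>0$ such that, for every $\ep>0$ and all large $k$, $\lambda^{-k}\sT^kZ\succeq(\rho_*+\ep^2)/(1+\gamma)$.
\end{proposition}

\begin{proposition}\label{p:weak}
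If $\beta<\infty$ and $c=0$, then weak disorder holds, and either $b>s$ or $\xi$ is constant.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:main}]
We first show that \eqref{mom} and $c>0$ imply \eqref{limit}. By Proposition \ref{p:tight}, $c<\infty$ and the sequence $W_n=(X_n-a_n)/(c\lambda^n)$ is tight. Let $Z$ be its limit in law along a subsequence $(n_j)$. By definition of $c$, we have $Z\succeq\rho_*$.

Suppose that $Z$ is not a translate of $Y$. Take $\gamma$ from Proposition \ref{p:rigid}, then a small $\ep$, then a large $k$. Let $F$ be the distribution function of $Z'=\lambda^{-k}\sT^kZ$. By \eqref{clamp},
\[
F'\le\frac{1+\ep}{1+\gamma}\,\rho_\ep^+\circ F\quad\text{a.e.}
\]
Set $L=(1+\gamma/2)\ep^4$. Since $\rho_\ep^+$ is $1/\ep$-Lipschitz, we get $Z'\in\cU(L,(1-\ep)\ep^4\rho_\ep^+)$ when $\ep$ is small in terms of $\gamma$.

By \eqref{rec} and \eqref{soft}, suitable translates of $W_{n_j+k}$ converge in law to $Z'$. Their distribution functions converge uniformly, because $F$ is continuous. As $\rho_\ep^+\ge\ep$, we have $W_N\in\cU(L,\ep^4\rho_\ep^+)$ for some arbitrarily large $N$. By \eqref{soft}, Theorem \ref{t:recipe} $(i)$ then applies to $V_n=X_{N+n}/(c\lambda^N)$. Taking the infimum over $u<v$ gives
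\[
1\ge(1-C\ep^\delta)(1+\gamma/2),
\]
which is false for small $\ep$.

So every subsequential limit is a translate of $Y$, with median $0$. Set $a_n'=a_n-c\lambda^nQ_Y(\frac12)$. Then $(X_n-a_n')/(c\lambda^n)\to Y$ in law. By the fixed point equation, $(X_{n+1}-sa_n')/(c\lambda^{n+1})\to Y$ as well, so $a_{n+1}'-sa_n'=o(\lambda^n)$. Since $\lambda<s$, the limit $\mu=\lim_na_n'/s^n$ exists and $a_n'=\mu s^n+o(\lambda^n)$. This proves \eqref{limit}.

Under \eqref{atom}, $Q_\xi$ is not constant on $(1-p_c,1)$. Proposition \ref{p:spread} with $n=0$ then gives $c>0$ for $\beta=\infty$ and for all large $\beta$. This proves $(i)$ and the second part of $(iii)$. Proposition \ref{p:weak} gives the first part of $(iii)$, and shows that one of the alternatives in $(ii)$ holds. Under weak disorder, $\PP(\frac12\le\mathcal Z_n/\E\mathcal Z_n\le K)$ stays away from $0$ for some $K$, which excludes \eqref{limit}.
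\end{proof}

\begin{proof}[Proof of Proposition \ref{p:fixed}]
Existence is in Lemma \ref{l:fixed}. Uniqueness follows by applying Theorem \ref{t:main} $(i)$ with another solution as $\xi$. A maximum of $b\ge2$ i.i.d.\ Gaussian r.v.s has different decay rates in its two tails, so $Y$ is not Gaussian.

To see that $\lambda<\sqrt s$ we use the idea of \cite{BKS}. Take standard Gaussian weights and $\beta=\infty$. Talagrand's inequality \cite[Theorem 5.1]{Ch} states that
\[
\Var X_n\le C\sum_e\frac{\|\partial_eX_n\|_2^2}{1+\log(\|\partial_eX_n\|_2/\|\partial_eX_n\|_1)} .
\]
Here $\partial_eX_n$ is the indicator that $e$ lies on the optimal path, which has probability $b^{-n}$. So $\Var X_n\le Cs^n/n$, while \eqref{limit} gives $\liminf_n\lambda^{-2n}\Var X_n>0$.
\end{proof}

\subsection{Proof of Proposition \ref{p:tight}}\label{s:tight}

Set $k=bs$. Since $\alpha>\alpha_c$, we can choose $\nu\in(1,\lambda)$ with $\nu^\alpha>k$. We realize \eqref{rec} as an almost sure identity on a $k$-ary tree. For a large $B$, we define on the same tree
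\[
\hat X_0=\min(X_0,B),\qquad\hat X_{n+1}=\min\big(X_{n+1},\ \Phi_\beta(\hat X_n^{ij})+B\nu^{n+1}\big).
\]
Since $\hat X_n\le X_n$, we have $0\le\hat X_{n+1}-\Phi_\beta(\hat X_n^{ij})\le B\nu^{n+1}$. Take $\ep=\ep_0$, and take $L$ with
\[
\ep L\ge B\nu+\beta^{-1}\log b\qquad\text{and}\qquad L\ge B-Q_{\hat X_0}(\ep^{15}).
\]
If $F_{\hat X_0}(x)\ge\ep^{15}$, then $F_{\hat X_0}(x+L)=1$. So $\hat X_0\in\cD(L,\ep^4\rho_\ep^-,\ep^{15})$. By Theorem \ref{t:recipe} $(ii)$, the sequence $\lambda^{-n}\hat X_n$, centred at its median, is tight.

It remains to prove that $p_n=\PP(R_n>0)\to0$, where $R_n=X_n-\hat X_n$. The function $\Phi_\beta$ is $1$-Lipschitz in each coordinate, so
\[
R_{n+1}\le\Big(\sum_{i,j}R_n^{ij}-B\nu^{n+1}\Big)_+ .
\]
Let $N$ be the number of nonzero terms in this sum. As $\alpha>1$, we have $(\sum R_n^{ij})^\alpha\le N^{\alpha-1}\sum(R_n^{ij})^\alpha$. By independence,
\[
\E\Big(\sum_{i,j}R_n^{ij}\Big)^\alpha\le k(1+k^\alpha p_n)\,\E R_n^\alpha .
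\]
Set $m_0=1+\E\xi_+^\alpha$ and $m_{n+1}=k(1+k^\alpha p_n)m_n$. By induction and Markov's inequality, $\E R_n^\alpha\le m_n$ and $p_n\le m_n(B\nu^n)^{-\alpha}$. Choose $B$ so large that
\[
\prod_{n\ge0}\big(1+2k^\alpha m_0B^{-\alpha}(k/\nu^\alpha)^n\big)\le2 .
\]
A second induction gives $m_n\le2m_0k^n$. Hence $p_n\to0$. \qed

\subsection{Proof of Proposition \ref{p:spread}}\label{s:spread}

To start Theorem \ref{t:recipe} $(i)$, we need a time at which no short interval has a large mass.

\begin{lemma}\label{l:spread}
Let $1-p_c<u<v<1$ and $\eta>0$. There is $k=k(u,v,\eta)$ such that, for every r.v.\ $X$ and every $L$ with $0<L<Q_X(v)-Q_X(u)$,
\[
\sup_t\PP(t\le\sT^kX\le t+L)\le\eta .
\]
\end{lemma}

\begin{proof}
For $\Delta,E>0$, say that $V$ has property $\mathcal P(\Delta,E)$ if
\[
\PP(V>t+L)\ge e^{-\Delta}\big(\PP(V\ge t)-e^{-E}\big)\qquad\text{for all }t .
\]
This implies $\PP(t\le V\le t+L)\le\Delta+e^{-E}$.

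\emph{Initial bound.} Realize $\sT^nX$ on $D_n$ with weights $Q_X(U_e)$, where the $U_e$ are i.i.d.\ uniform. Let $\zeta_n$ be the probability that some path has $U_e>u$ on all its edges. Since $1-u<p_c$, we have $\zeta_n\to0$. Since $\zeta_{n+1}\le b\zeta_n^s$, the number $E_0=-\log\zeta_n$ grows exponentially in $n$.

Outside this event, an optimal path has an edge with $U_e\le u$. Now resample $U_e$ at one uniformly chosen edge, which preserves the law. With conditional probability at least $(1-v)(bs)^{-n}$, the passage time increases by more than $L$. So $\sT^nX$ has property $\mathcal P(\Delta_0,E_0)$, with $\Delta_0=n\log(bs)-\log(1-v)$.

\emph{Improvement.} Suppose that $V$ has property $\mathcal P(\Delta,E)$ with $E\ge\max(\Delta,1)$. We claim that
\begin{equation}\label{improve}
\sT V\text{ has property }\mathcal P\big(\Delta(1-\tfrac1{4E}),\ E-\log(2b)\big),
\end{equation}
provided $E>\log(2b)$. Set $r=e^{-\Delta}$ and $\zeta=e^{-E}$, and fix $t$. For $p\in(0,1)$ let
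\[
f(p)=\PP\big(V\ge t-Q_V(1-p)\big),\qquad f^+(p)=\PP\big(V>t+L-Q_V(1-p)\big),
\]
and let $f=0$ on $[1,\infty)$. If $V'$ is an independent copy of $V$, then
\[
z:=\PP(V+V'\ge t)=\int_0^1f,\qquad\PP(V+V'>t+L)=\int_0^1f^+ .
\]
We have two lower bounds on $f^+$. First, $f^+\ge r(f-\zeta)$. Second, if $p/r+\zeta<p'<1$, then $\PP(V>Q_V(1-p')+L)>p$, so $Q_V(1-p)>Q_V(1-p')+L$. Hence $f^+(p)\ge f(p/r+\zeta)$ for a.e.\ $p$. We use the second bound on $(0,a)$ and the first on $(a,1)$, where $a\le r$:
\[
\int_0^1f^+\ge r\Big(z+\int_a^{a/r}f-2\zeta\Big).
\]
The intervals $[r^j,r^{j-1}]$, for $1\le j\le m=\lceil E/\Delta\rceil$, cover $[\zeta,1]$. On one of them the integral of $f$ is at least $(z-\zeta)/m$. Therefore $\int_0^1f^+\ge r(1+1/m)(z-2\zeta)$. As $1+1/m\ge1+\Delta/(2E)\ge e^{\Delta/(4E)}$, the sum $V+V'$ has property $\mathcal P(\Delta(1-\frac1{4E}),E-\log2)$.

Adding further independent summands preserves this property. For the maximum, the function $\kappa(z)=1-(1-z)^b$ is concave and $b$-Lipschitz. So $\kappa(r'(z-\zeta')_+)\ge r'(\kappa(z)-b\zeta')$ for all $r'\in(0,1]$ and $\zeta'>0$. This proves \eqref{improve}.

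\emph{Conclusion.} For large $n$ we have $\Delta_0\le\sqrt{E_0}$. We apply \eqref{improve} repeatedly, until the second parameter first drops below $\sqrt{E_0}$. The sum of the successive values of $1/(4E)$ is at least $c_0\log E_0$. So the first parameter ends below $\Delta_0E_0^{-c_0}$, which tends to $0$ as $n\to\infty$, while the second one tends to infinity. None of these quantities depends on $X$ or $L$.
\end{proof}

To prove Proposition \ref{p:spread}, let $\ep=\ep_0$ be given by Theorem \ref{t:recipe} for some fixed $\nu$. Set $k=k(u,v,\ep^5)$ and $K=2\ep^{-1}s^k\log b$. Choose $L$ with $K/\beta<2L<Q_{X_n}(v)-Q_{X_n}(u)$. By \eqref{soft}, there is a coupling in which $0\le X_{n+k}-\sT^kX_n\le s^k\beta^{-1}\log b\le L$. By Lemma \ref{l:spread}, applied with $2L$, every interval of length $L$ has mass at most $\ep^5$ under the law of $X_{n+k}$. By \eqref{clamp}, $X_{n+k}\in\cU(L,\ep^4\rho_\ep^+)$. Since $\beta^{-1}\log b\le\ep L$, Theorem \ref{t:recipe} $(i)$ gives $c>0$. \qed

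\subsection{Proof of Proposition \ref{p:rigid}}\label{s:rigid}

\emph{Step 1: a gain at some level.} The r.v.\ $Z$ has a bounded density, so $f_{\sS Z}$ is continuous. By Lemma \ref{l:chain}, $f_{\sS Z}\le\rho_*^{\star s}\circ F_{\sS Z}$ on $\R$. If equality held everywhere, $\sS Z$ would be a translate of $\sS Y$, and $\Var Z=\Var Y$. But $Z\law\phi(Y)$ where $\phi$ expands distances, so $Z$ would be a translate of $Y$.

Hence the inequality is strict at some $x_0$, and $u_0=F_{\sS Z}(x_0)\in(0,1)$. It is strict on the whole compact set $\{F_{\sS Z}=u_0\}$, and therefore at all $x$ such that $F_{\sS Z}(x)$ is close to $u_0$, with a uniform margin. Replace the strictly concave function $\rho_*^{\star s}$ by its chord on a short interval around $u_0$. This gives $\sigma\in\cC$ with $\sS Z\succeq\sigma$, $\sigma\ne\rho_*^{\star s}$ and $\rho_*^{\star s}/\lambda_1\le\sigma\le\rho_*^{\star s}$.

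Set $\rho_0=\lambda M\sigma$, which differs from $\rho_*$, and $\rho_{k+1}=\lambda T\rho_k$. By Lemma \ref{l:chain} and induction, the $\rho_k$ are full and
\begin{equation}\label{rhok}
\lambda^{-k-1}\sT^{k+1}Z\succeq\rho_k,\qquad\rho_*/\lambda_1\le\rho_k\le\rho_* .
\end{equation}

\emph{Step 2: a gain at every level.} Let $\tilde\rho\le\rho$ and $\pi$ be full profiles. We claim that $\tilde\rho\star\pi\le\rho\star\pi$, with strict inequality on $(0,1)$ if $\tilde\rho\ne\rho$ and $\pi$ is strictly concave.

Let $V$ have profile $\rho$ and $\phi(V)$ have profile $\tilde\rho$, where $\phi(y)-y$ is continuous and nondecreasing. Let $G$ be a distribution function with profile $\pi$. Given $u\in(0,1)$, choose $t$ and $\tilde t$ such that $A=G(t-V)$ and $\tilde A=G(\tilde t-\phi(V))$ both have mean $u$. Then $(\rho\star\pi)(u)=\E\pi(A)$ and $(\tilde\rho\star\pi)(u)=\E\pi(\tilde A)$. There is $y_0$ with $t-y_0=\tilde t-\phi(y_0)$, and $A$ always lies between $z=G(t-y_0)$ and $\tilde A$. So
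\[
\pi(\tilde A)-\pi(A)\le\pi'(z)(\tilde A-A),
\]
where $\pi'$ is a one-sided derivative. If $\pi$ is strictly concave, this is strict whenever $A\ne\tilde A$. Taking expectations proves the claim.

It follows that $\rho_0^{\star s}\le\rho_0\star\rho_*^{\star(s-1)}<\rho_*^{\star s}$, so $\rho_1<\rho_*$ on $(0,1)$.

\emph{Step 3: a uniform gain.} Fix a small $\ep_1$ and set $\ep_k=2^{1-k}\ep_1$. By Step 2, there is $\gamma_1>0$ such that the following holds for $k=1$:
\begin{equation}\label{gain}
(1+\gamma_k)\rho_k\le\rho_*\quad\text{on }[\ep_k,1-\ep_k].
\end{equation}
Assume \eqref{gain} at rank $k$, and consider a r.v.\ with profile $\rho_k$. Apply Lemma \ref{l:chain} to it, with $\rho=\rho_*$ and $J=(\ep_k,1-\ep_k)$. By \eqref{rhok}, Lemma \ref{l:out} and \eqref{range}, we get \eqref{gain} at rank $k+1$, with $\gamma_{k+1}=\gamma_k(1-C\ep_k^\delta)$. Thus $\gamma=\inf_k\gamma_k>0$. For large $k$ we have $\gamma\rho_*\le\ep^2$ outside $[\ep_k,1-\ep_k]$. So $(1+\gamma)\rho_k\le\rho_*+\ep^2$ on $[0,1]$, and we conclude by \eqref{rhok}. \qed

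\subsection{Proof of Proposition \ref{p:weak}}\label{s:weak}

In this proof constants may depend on the law of $\xi$ and on $\beta$. Since $p_c\le bp_c^s$, we can fix $p<p_c$ with $bsp^{s-1}>1$. Set $V_n=\exp\big(\beta(X_n-Q_{X_n}(1-p))\big)$. Then $\PP(V_n\ge1)\ge p$. As $c=0$, Proposition \ref{p:spread} gives $\sup_n\PP(V_n>x)\to0$ as $x\to\infty$. For some constants $c_n>0$,
\[
V_{n+1}\law c_n\sum_{i\le b}\prod_{j\le s}V_n^{ij},
\]
and the two previous facts imply that $1/C_1\le c_n\le C_1$ for some $C_1\ge1$.

For $\theta\in[0,2]$ we have $\E V_{n+1}^\theta\ge C_1^{-2}(\E V_n^\theta)^s$. So if $\sup_n\E V_n^\theta$ is finite, it is at most $C_1^2$. The set of such $\theta$ is therefore a closed interval containing $0$. From now on $\theta$ is its right endpoint. We set $m_n=\E V_n^\theta$ and $t_n(x)=\E[V_n^\theta;V_n>x]$.

If $\theta<2$, there cannot exist $\kappa,K>1$ and $x_0$ such that
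\begin{equation}\label{grow}
\pi_{n+1}(x/K)\ge\kappa\,\pi_n(x)\qquad\text{for all }n\ge0,\ x\ge x_0,
\end{equation}
where $\pi_n$ is either $t_n$ or $t_n/m_n$. Indeed, iterating \eqref{grow} gives $\sup_n\pi_n(x_0K^j)=O(\kappa^{-j})$, which bounds a moment of order larger than $\theta$.

Suppose $\theta=0$. Consider the event that exactly one $V_n^{ij}$ exceeds $x$ and the others on its branch are at least $1$. It gives, for large $x$,
\[
t_{n+1}(x/C_1)\ge bs\,t_n(x)\,(p-t_n(x))^{s-1}(1-t_n(x))^{bs}.
\]
This implies \eqref{grow}. So $\theta>0$.

Fix a small $\eta>0$ and $z\in(0,1)$ with $z^\theta\le\eta p$. Under the law of $V_n$ tilted by $V_n^\theta$, the event $\{V_n<z\}$ has probability at most $\eta$. Let $\Pi$ be a product of $s$ independent copies of $V_n$. By Harris' inequality for the tilted law,
\[
\E[\Pi^\theta;\,\Pi>xz^{s-1}]\ge(1-\eta)^s\big(m_n^s-(m_n-t_n(x))^s\big).
\]
Now consider the event that exactly one of the $b$ products exceeds $xz^{s-1}$. For some $K$ and all large $x$, uniformly in $n$, we get
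\begin{equation}\label{tn}
t_{n+1}(x/K)\ge(1-\eta)^{s+1}\,b\,c_n^\theta\big(m_n^s-(m_n-t_n(x))^s\big).
\end{equation}

Suppose $\theta\le1$. Then $m_{n+1}\le bc_n^\theta m_n^s$. For large $x$, $\pi_n(x)=t_n(x)/m_n$ is at most $1-p/(2C_1^2)$. By \eqref{tn},
\[
\pi_{n+1}(x/K)\ge(1-\eta)^{s+1}(2-\pi_n(x))\,\pi_n(x),
\]
which is \eqref{grow} for small $\eta$. So $\theta>1$. As $\E V_n\ge p$, weak disorder holds.

Suppose now that $b\le s$. Replace $V_n$ by $V_n/\E V_n$; then \eqref{tn} holds with $c_n=1/b$. By uniform integrability and Jensen's inequality, $m_n-t_n(x)\ge1-\eta$ for large $x$. Hence
\[
t_{n+1}(x/K)\ge(1-\eta)^{2s}sb^{1-\theta}t_n(x).
\]
If $\theta<2$, then $sb^{1-\theta}>1$ and we get \eqref{grow} again. So $\theta=2$, and $v_n=\Var V_n$ is bounded. But $v_{n+1}=((1+v_n)^s-1)/b\ge v_n+v_n^2/b$. This forces $v_0=0$, so $\xi$ is constant. \qed

\subsection{Proof of Theorem \ref{t:sharp}}\label{s:sharp}

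Suppose that \eqref{atom} fails. With probability at least $p_c$, some path of $D_n$ carries only the maximal weight. So $X_n$ has an atom of mass at least $p_c$ for every $n$, and no normalization has a continuous limit law.

Suppose next that $(X_n-a_n)/\sigma_n\to Y$ in law for some $a_n\in\R$ and $\sigma_n>0$. We show that $\E\xi_+^\alpha<\infty$ for every $\alpha\in(0,\alpha_c)$. Choose $\nu>\lambda$ and $\kappa$ with $\nu^\alpha<\kappa<bs$. By the fixed point equation and convergence of types, $\sigma_{n+1}/\sigma_n\to\lambda$. So $\nu^{-n}(X_n-a_n)$ is tight, and $a_{n+1}-sa_n=O(\nu^n)$.

Set $\pi_n(x)=\PP(X_n-a_n>x)$. Consider the event that exactly one $X_n^{ij}-a_n$ exceeds $x$, and that the others are at least $-K'\nu^n$, where $K'$ is large. By tightness, there is $K$ such that
\[
\pi_{n+1}(x-K\nu^n)\ge\kappa\,\pi_n(x)\qquad\text{for all }n\ge0,\ x\ge K\nu^n .
\]
Iterating gives $\pi_0\big(K\sum_{j<n}\nu^j\big)\le\kappa^{-n}$ for all $n$. Since $\nu^\alpha<\kappa$, we get $\E\xi_+^\alpha<\infty$. \qed

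\end{document}
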